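\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\lap}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Second derivatives for the $p$-Laplacian]{Second derivatives for the $p$-Laplacian in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $p$-harmonic functions in $\R^3$ have locally square integrable weak second derivatives for every $1<p<\infty$. The classical range is $p<5$. More generally, we show that viscosity solutions of
$$
|\nabla u|^{2-p}\div(|\nabla u|^{p-2}\nabla u)=f\qquad\text{in } B_1\subset\R^3,
$$
with $f$ bounded and continuous, belong to $W^{2,q}_{\rm loc}$ for some $q=q(p)>2$. The same holds for the $p$-obstacle problem with a $C^{1,1}$ obstacle. The proof treats large and small gradients separately, and controls the second regime by the Gauss--Bonnet theorem on level surfaces.
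\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem formulation}
A function $u\in W^{1,p}_{\rm loc}$, $1<p<\infty$, is called $p$-harmonic if it is a weak solution of
$$
\lap_p u=\div(|\nabla u|^{p-2}\nabla u)=0.
$$
Such a function has a H\"older continuous gradient and is smooth where $\nabla u\ne0$. It is an old question whether its second derivatives exist in the Sobolev sense across the critical set, and whether they are square integrable. In the plane the answer is yes. In dimensions $n\ge3$ the question has remained open for large $p$.

We settle it for $n=3$. For every $p$ we show that $u\in W^{2,2}_{\rm loc}$, and in fact that
$$
\int_{B_{1/2}}\frac{|D^2u|^2}{|\nabla u|}\,dx\le C(p)\int_{B_{3/4}}|\nabla u|\,dx .
$$
The power of the gradient in this estimate does not depend on $p$.

Our main result concerns the normalized $p$-Poisson equation
\begin{equation}\label{eq:main}
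\lap_p^Nu:=\lap u+(p-2)\frac{D^2u\,\nabla u\cdot\nabla u}{|\nabla u|^2}=f,
\end{equation}
where $f$ is bounded and continuous. Solutions are understood in the viscosity sense, using the semicontinuous envelopes of the operator where the gradient of the test function vanishes. For $f\equiv0$ they are exactly the $p$-harmonic functions. We prove that in $\R^3$ all solutions belong to $W^{2,q}_{\rm loc}$ for
$$
2\le q<2+\frac{\alpha}{1-\alpha},
$$
where $\alpha$ is the exponent in the interior $C^{1,\alpha}$ estimate for $p$-harmonic functions. In the last part of the paper we deduce the same regularity, across the free boundary, for the $p$-obstacle problem. We obtain nothing new in dimensions $n\ge4$.

\subsection{Known results}
For the $C^{1,\alpha}$ theory we refer to \cite{DB83}, \cite{Lew83} and \cite{Tol84}. In the plane the gradient is a quasiregular map, which gives $W^{2,2}$ regularity for all $p$, see \cite{BI87}. The optimal planar regularity is due to Iwaniec and Manfredi \cite{IM89}.

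In higher dimensions, Manfredi and Weitsman \cite{MW88} used the Cordes condition to prove that $u\in W^{2,2}_{\rm loc}$ when $p<3+\frac2{n-2}$. For $n=3$ this means $p<5$. Dong, Peng, Zhang and Zhou \cite{DPZZ20} obtained $W^{2,q}$ estimates with $q>2$ in the same range, together with weighted estimates. Sarsa \cite{Sar22} proved that $|\nabla u|^\gamma\nabla u\in W^{1,2}_{\rm loc}$ whenever
$$
\gamma>\frac12\Big(p-3-\frac{p-1}{n-1}\Big),
$$
which for $n=3$ reads $\gamma>(p-5)/4$. Very recently, Kim \cite{Kim26} lowered this threshold, for $n\geq3$ and $p>2$, by a positive amount depending on $n$ and $p$. Theorem \ref{thm:hom} below gives every $\gamma\ge-1/2$ for every $p$ when $n=3$. To our knowledge, it was not known in any dimension $n\ge3$ that weak second derivatives exist for all $p$.

The field $|\nabla u|^{p-2}\nabla u$ is differentiable under weak assumptions on $\lap_pu$, see \cite{CM18} and \cite{DKM26}. For $p>2$ this does not control $D^2u$, since the weight vanishes at critical points. The existence of second derivatives is stated as an open problem in \cite{CM18}. Recent progress on the exponent $\alpha$ can be found in \cite{LL26} and \cite{MWZ26}. For equation \eqref{eq:main}, $C^{1,\beta}$ estimates were proved in \cite{APR17}, and $W^{2,2}$ estimates for a restricted range of $p$ around $2$ in \cite{AR18}.

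\subsection{Main idea}
We follow the scheme by which Andersson, Lindgren and Shahgholian \cite{ALS15} proved optimal growth in the $p$-obstacle problem. At each point and scale there are two alternatives. Either the gradient is large and linear theory applies, or it is small and one rescales and uses an estimate that is insensitive to the degeneracy. In \cite{ALS15} that estimate is the weak Harnack inequality at a contact point. To integrate $D^2u$ we need instead to know how much room the balls of the second kind can occupy. We then sum over the scales at which one alternative gives way to the other. This summation is in the spirit of Caffarelli's perturbation method \cite{CC95} and of the regularity scale in \cite{CN13}.

The missing information comes from the weighted estimate stated above. Its proof starts from the divergence structure of $(\lap u)^2-|D^2u|^2$, as do \cite{CM18}, \cite{DPZZ20} and \cite{Sar22}. One term has no sign, and estimating it pointwise is what restricts $p$. In $\R^3$ this term is the Gauss curvature of the level surfaces. With the weight $|\nabla u|^{-1}$ it can be integrated by the Gauss--Bonnet theorem, while the maximum principle rules out closed level surfaces.

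This use of Gauss--Bonnet is due to Stern \cite{Ste22}, who applied it to harmonic maps in the study of scalar curvature; see also \cite{BKKS22}. It was applied to $p$-capacitary potentials with $p<3$ in \cite{AMMO22} and \cite{HMT24}. What we add is a local version, which serves as a Caccioppoli inequality for all $p$.

\section{The homogeneous problem}
From now on all balls are in $\R^3$, and $|D^2u|$ denotes the Frobenius norm. Quotients with $|\nabla u|$ in the denominator are set equal to zero where $\nabla u=0$. Recall that $D^2u=0$ a.e.\ on that set if $u\in W^{2,1}_{\rm loc}$.

\begin{thm}\label{thm:hom}
Let $p\in(1,\infty)$ and let $u$ be $p$-harmonic in $B_1\subset\R^3$. Then $u\in W^{2,2}_{\rm loc}(B_1)$ and
\begin{equation}\label{eq:weighted}
\int_{B_{1/2}}\frac{|D^2u|^2}{|\nabla u|}\,dx\le Cc_p^2\int_{B_{3/4}}|\nabla u|\,dx,\qquad c_p=p-1+\frac1{p-1},
\end{equation}
where $C$ is an absolute constant. Moreover, $|\nabla u|^{1/2}$ and $|\nabla u|^\gamma\nabla u$, for every $\gamma\ge-1/2$, belong to $W^{1,2}_{\rm loc}(B_1)$.
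\end{thm}

We begin with the geometric part of the proof. For a smooth function $v$, let $K(x)$ be the Gauss curvature of the level surface of $v$ through $x$. We put $K(x)=0$ if $\nabla v(x)=0$.

\begin{lem}\label{lem:GB}
Let $v$ be smooth in a neighborhood of $\overline B_r$. Suppose that for every open set $U\Subset B_r$ the maximum and the minimum of $v$ over $\overline U$ are attained on $\dd U$. If $K|\nabla v|\in L^1(B_r)$, then
$$
\int_{B_r}K|\nabla v|\,dx\le2\int_{\dd B_r}\Big(|D^2v|+\frac2r|\nabla v|\Big)\,dS.
$$
\end{lem}

\begin{proof}
By Sard's theorem, almost every $t$ is a regular value both of $v$ and of its restriction to $\dd B_r$. For such $t$, the set $\Sigma_t=\{v=t\}\cap\overline B_r$ is empty or a compact smooth surface with boundary $\dd\Sigma_t=\Sigma_t\cap\dd B_r$.

Every component $S$ of $\Sigma_t$ has non-empty boundary. Otherwise $S$ is a closed surface in $B_r$, and by the Jordan--Brouwer theorem it bounds an open set $U\Subset B_r$. Then $v\equiv t$ in $U$, which is impossible for a regular value. It follows that $\chi(S)\le1$.

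Let $\kappa$ be the curvature vector of $\dd\Sigma_t$, regarded as a union of closed curves in $\R^3$. The geodesic curvature satisfies $|k_g|\le|\kappa|$, and Fenchel's theorem gives $\int_{\dd S}|\kappa|\,ds\ge2\pi$. By the Gauss--Bonnet theorem,
$$
\int_SK\,dS=2\pi\chi(S)-\int_{\dd S}k_g\,ds\le2\int_{\dd S}|\kappa|\,ds.
$$
Summing over the components, we obtain
\begin{equation}\label{eq:GB}
\int_{\Sigma_t}K\,dS\le2\int_{\dd\Sigma_t}|\kappa|\,ds.
\end{equation}

To estimate $\kappa$, let $N=x/r$, let $\nabla_Sv=\nabla v-v_NN$ be the tangential gradient on $\dd B_r$, and let $\tau$ be the unit tangent of $\dd\Sigma_t$. Differentiating the relations $|x|^2=r^2$ and $v=t$ twice along the curve gives
$$
\kappa\cdot N=-\frac1r,\qquad \kappa\cdot\nabla_Sv=-D^2v\,\tau\cdot\tau+\frac{v_N}r.
$$
Since $\kappa\perp\tau$, the vector $\kappa$ lies in the span of the orthogonal vectors $N$ and $\nabla_Sv$. Hence
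$$
|\kappa|\,|\nabla_Sv|\le|D^2v|+\frac2r|\nabla v|.
$$
We now integrate \eqref{eq:GB} in $t$. The lemma follows from the coarea formula, used in $B_r$ on the left and in $\dd B_r$ on the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Let $v=v_\e$ be the smooth approximation of $u$ in $B_{7/8}$ given by Proposition \ref{prop:approx} in the appendix, and write $w=|\nabla v|$. Then
\begin{equation}\label{eq:reg}
\lap v+(p-2)\frac{D^2v\,\nabla v\cdot\nabla v}{\e^2+w^2}=0.
\end{equation}
This equation is uniformly elliptic, so $v$ satisfies the maximum principle required in Lemma \ref{lem:GB}. Fix $r\le3/4$.

\medskip
\noindent{\bf Step 1: A divergence identity.}
At a point where $w>0$, choose an orthonormal basis with $e_3=\nabla v/w$. Equation \eqref{eq:reg} becomes
$$
T:=v_{11}+v_{22}=-\mu v_{33},\qquad \mu=1+(p-2)\frac{w^2}{\e^2+w^2}.
$$
Since $\mu$ lies between $1$ and $p-1$, we have $2\le\mu+1/\mu\le c_p$. Put
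$$
J=v_{11}v_{22}-v_{12}^2=w^2K,\qquad G=v_{13}^2+v_{23}^2+\mu v_{33}^2 ,
$$
and set $J=G=0$ where $w=0$. Note that $G=v_{13}^2+v_{23}^2-Tv_{33}\ge0$ and that
\begin{equation}\label{eq:hess}
|D^2v|^2=T^2-2J+2(v_{13}^2+v_{23}^2)+v_{33}^2\le c_pG-2J.
\end{equation}

Consider the smooth vector field $Z=\lap v\,\nabla v-D^2v\,\nabla v$. In our basis, $Z=w(-v_{13},-v_{23},T)$ and $\nabla w=(v_{13},v_{23},v_{33})$. Therefore $|Z|\le2w|D^2v|$ and
$$
\div Z=(\lap v)^2-|D^2v|^2=2J-2G,\qquad Z\cdot\nabla w=-wG.
$$
With $w_\delta=(w^2+\delta)^{1/2}$, $\delta>0$, we find
$$
-\div\frac Z{w_\delta}=\frac1{w_\delta}\Big(\Big(2-\frac{w^2}{w_\delta^2}\Big)G-2J\Big)\ge\frac{G-2J}{w_\delta}
$$
where $w>0$. The left-hand side vanishes a.e.\ on $\{w=0\}$, because $Z=0$ and $D^2v=0$ a.e.\ there. The divergence theorem now gives
\begin{equation}\label{eq:flux}
\int_{B_r}\frac{G-2J}{w_\delta}\,dx\le2\int_{\dd B_r}|D^2v|\,dS.
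\end{equation}

\medskip
\noindent{\bf Step 2: Integrability for fixed $\e$.}
Choose $\sigma=\sigma(\e,p)>0$ so that $\mu\le3/2$ when $0<w<\sigma$. At such points
$$
2J\le\tfrac12T^2\le\tfrac12\mu G\le\tfrac34G .
$$
Thus $G\le4(G-2J)$, and \eqref{eq:hess} yields $|D^2v|^2\le4c_p(G-2J)$. On $B_r\cap\{w\ge\sigma\}$ the integrand in \eqref{eq:flux} is bounded independently of $\delta$. Letting $\delta\to0$ in \eqref{eq:flux}, we conclude by monotone convergence that $|D^2v|^2/w\in L^1(B_r)$.

The bound so obtained depends on $\e$, and we only use that it is finite. It shows that $K w=J/w$ is integrable. By dominated convergence, it also shows that \eqref{eq:flux} holds with $w$ in place of $w_\delta$.

\medskip
\noindent{\bf Step 3: The uniform estimate.}
We rewrite \eqref{eq:hess} as
$$
\frac{|D^2v|^2}w\le c_p\frac{G-2J}w+2(c_p-1)Kw.
$$
Both coefficients are positive. Hence Step 2 and Lemma \ref{lem:GB} give
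\begin{equation}\label{eq:ball}
\int_{B_r}\frac{|D^2v|^2}w\,dx\le6c_p\int_{\dd B_r}\Big(|D^2v|+\frac2rw\Big)\,dS.
\end{equation}
Let $\eta(r)=\min(1,(3-4r)^+)$. We multiply \eqref{eq:ball} by $-(\eta^2)'(r)=8\eta(r)$ and integrate over $1/2<r<3/4$. Writing $\eta=\eta(|x|)$, we obtain
\begin{align*}
\int\eta^2\frac{|D^2v|^2}w\,dx&\le48c_p\int_{B_{3/4}}\eta\,(|D^2v|+4w)\,dx\\
&\le\frac12\int\eta^2\frac{|D^2v|^2}w\,dx+Cc_p^2\int_{B_{3/4}}w\,dx.
\end{align*}
The first term on the right is finite by Step 2 and can be absorbed. This proves \eqref{eq:weighted} for $v_\e$.

\medskip
\noindent{\bf Conclusion:}
As $\e\to0$, $\nabla v_\e\to\nabla u$ uniformly in $B_{3/4}$. In particular the gradients are uniformly bounded, so Step 3 bounds $D^2v_\e$ in $L^2(B_{1/2})$. Hence $u\in W^{2,2}(B_{1/2})$, and for each $s>0$
$$
(|\nabla v_\e|+s)^{-1/2}D^2v_\e\rightharpoonup(|\nabla u|+s)^{-1/2}D^2u\quad\text{weakly in }L^2(B_{1/2}).
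$$
Lower semicontinuity, followed by $s\to0$, gives \eqref{eq:weighted}. By translation and scaling, the same holds in any ball contained in $B_1$.

Finally, $|\nabla u|^{1/2}$ and $|\nabla u|^\gamma\nabla u$ are continuous. Outside the critical set their derivatives are bounded by $C(\gamma)|\nabla u|^{-1/2}|D^2u|$ times a locally bounded function. The last assertion thus follows from Proposition \ref{prop:ext}.
\end{proof}

\section{The inhomogeneous problem}
Fix $\alpha\in(0,1)$ such that all $p$-harmonic functions $h$ in $B_1\subset\R^3$ satisfy
\begin{equation}\label{eq:alpha}
[\nabla h]_{C^{\alpha}(B_{1/2})}\le C(p,\alpha)\sup_{B_1}|\nabla h|.
\end{equation}
Such an exponent exists by Proposition \ref{prop:C1a}. We can now state our main theorem.

\begin{thm}\label{thm:main}
Let $p\in(1,\infty)$ and let $u$ be a bounded viscosity solution of $\lap_p^Nu=f$ in $B_1\subset\R^3$, where $f\in C(B_1)\cap L^\infty(B_1)$. Suppose that
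\begin{equation}\label{eq:q}
2\le q<2+\frac\alpha{1-\alpha}.
\end{equation}
Then $u\in W^{2,q}(B_{1/2})$, and for every affine function $\ell$
\begin{equation}\label{eq:W2q}
\|D^2u\|_{L^q(B_{1/2})}\le C\big(\|u-\ell\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\big),
\end{equation}
where $C=C(p,\alpha,q)$.
\end{thm}

The equation is not invariant under the subtraction of affine functions, so the freedom to choose $\ell$ is part of the assertion. It will be needed in the next section.

For the rest of this section $q$ is fixed as in \eqref{eq:q}, $w=|\nabla u|$, and constants depend only on $p$, $\alpha$ and $q$ unless we say otherwise. The points that are degenerate at scale $r$ form the set
$$
E_r=E_r(u)=\Big\{x:\ \inf_{B_r(x)}w\le\frac12\sup_{B_r(x)}w\Big\}.
$$
Directly from the definition,
\begin{equation}\label{eq:mono}
x\in E_r\ \text{ and }\ B_r(x)\subset B_s(y)\quad\Longrightarrow\quad y\in E_s.
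\end{equation}
We first dispose of the balls in which the gradient is large.

\begin{lem}\label{lem:large}
Let $u$ solve \eqref{eq:main} in $B_1$. Suppose that $M/2\le w\le M$ and $|f|\le M$ in $B_1$, for some $M>0$. Then $u\in W^{2,q}(B_{1/2})$ and \eqref{eq:W2q} holds. In particular, $\|D^2u\|_{L^q(B_{1/2})}\le CM$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:C1a}, $\nabla u/M$ is bounded in $C^\beta(B_{3/4})$. Since $w\geq M/2$, the same is true of the uniformly elliptic coefficients
$$
a^{ij}(x)=\delta_{ij}+(p-2)\frac{u_i(x)u_j(x)}{w(x)^2}.
$$
A test function touching $u$ has the same gradient as $u$ at the point of contact. Hence $u$, and therefore also $u-\ell$, is a viscosity solution of the linear equation $a^{ij}\dd_{ij}v=f$. Proposition \ref{prop:linear} gives \eqref{eq:W2q}. For the last claim take $\ell=u(0)$.
\end{proof}

Next we use Theorem \ref{thm:hom} to measure the degenerate set of a $p$-harmonic function.

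\begin{lem}\label{lem:size}
Let $u$ be $p$-harmonic in $B_2$ with $w\le1$. Then for $0<\theta\le1/16$
$$
\int_{E_\theta\cap B_1}w^q\,dx\le C_1\theta^{2+\alpha(q-1)}.
$$
\end{lem}

\begin{proof}
Let $x\in E_\theta\cap B_1$. From \eqref{eq:alpha} and the definition of $E_\theta$,
\begin{equation}\label{eq:first}
w(x)\le\sup_{B_\theta(x)}w\le2\Big(\sup_{B_\theta(x)}w-\inf_{B_\theta(x)}w\Big)\le C\theta^\alpha.
\end{equation}
Put $\psi=\sqrt w$. We claim that also
\begin{equation}\label{eq:second}
w(x)\le C\theta^2\fint_{B_{4\theta}(x)}|\nabla\psi|^2\,dy.
\end{equation}
The claim is invariant under translations, dilations and multiplication of $u$ by a constant. In proving it we may thus take $x=0$ and $\theta=1$, and drop the assumption $w\le 1$. We may also assume that $\psi$ has mean value $1$ over $B_4$, since there is nothing to prove if $\psi\equiv0$ there. Let
$$
\delta^2=\fint_{B_4}|\psi-1|^2\,dy,\qquad\text{so that}\qquad\fint_{B_4}w\,dy=1+\delta^2.
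$$
If $\delta\le1$, then \eqref{eq:C1aL1} gives a uniform H\"older bound for $\psi$ in $B_2$. Hence there is $\delta_0(p)>0$ such that $\delta\le\delta_0$ implies $|\psi-1|\le1/10$ in $B_1$. But then $\inf_{B_1}w>\frac12\sup_{B_1}w$, contrary to $0\in E_1$. Therefore $\delta>\delta_0$. By \eqref{eq:C1aL1} and Poincar\'e's inequality,
$$
w(0)\le C(1+\delta^2)\le C\delta^2\le C\fint_{B_4}|\nabla\psi|^2\,dy.
$$
This proves \eqref{eq:second}.

Combining \eqref{eq:first} and \eqref{eq:second} and using Fubini's theorem, we get
$$
\int_{E_\theta\cap B_1}w^q\,dx\le C\theta^{\alpha(q-1)}\theta^2\int_{B_{5/4}}|\nabla\psi|^2\,dy.
$$
Since $|\nabla\psi|^2\le|D^2u|^2/w$ a.e., the last integral is bounded by Theorem \ref{thm:hom} and a covering argument.
\end{proof}

The upper bound in \eqref{eq:q} says exactly that $2+\alpha(q-1)>q$. This gain survives in the presence of a right-hand side, except where the gradient is at most a multiple of the radius.

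\begin{lem}\label{lem:decay}
For every $\e>0$ there are an integer $m\ge4$ and a number $\Lambda\ge1$, depending on $\e,p,\alpha,q$, with the following property. If $u$ is a Lipschitz solution of \eqref{eq:main} in $B_{4r}(x)$ with $|f|\le1$, and $\theta=2^{-m}$, then
$$
\int_{E_{\theta r}\cap B_r(x)}w^q\,dy\le\e\theta^q\int_{B_{4r}(x)}w^q\,dy+\int_{B_r(x)\cap\{w\le\Lambda r\}}w^q\,dy.
$$
\end{lem}

\begin{proof}
Let $M=\sup_{B_{2r}(x)}w$.

\medskip
\noindent{\bf Case 1: When $M\le\Lambda r$.} The last integral is then taken over all of $B_r(x)$, and the inequality is obvious.

\medskip
\noindent{\bf Case 2: When $M>\Lambda r$.} Define
$$
\tilde u(y)=\frac{u(x+ry)-u(x)}{rM},\qquad\tilde w=|\nabla\tilde u|.
$$
Then $\tilde u$ solves \eqref{eq:main} in $B_4$ with a right-hand side bounded by $1/\Lambda$, and $\sup_{B_2}\tilde w=1$. By \eqref{eq:C1aL1},
$$
1\le C_2\Big(\fint_{B_4}\tilde w\,dy+\frac1\Lambda\Big).
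$$
If $\Lambda\ge2C_2$, it follows that $\int_{B_4}\tilde w^q\,dy\ge c_0$ for some $c_0(p,q)>0$. We fix $\theta=2^{-m}$ so small that
$$
2C_1\theta^{2+\alpha(q-1)}\le\e c_0\theta^q.
$$
After scaling back, it is enough to show that for $\Lambda$ large
\begin{equation}\label{eq:compact}
\int_{E_\theta(\tilde u)\cap B_1}\tilde w^q\,dy\le2C_1\theta^{2+\alpha(q-1)}.
\end{equation}

Suppose not. Then \eqref{eq:compact} fails for a sequence of solutions $u_k$ in $B_2$, with $u_k(0)=0$ and $|\nabla u_k|\le1$, whose right-hand sides tend to zero uniformly. By Proposition \ref{prop:C1a}, a subsequence converges in $C^1_{\rm loc}(B_2)$. The limit $h$ is a viscosity solution of $\lap_p^Nh=0$, and so it is $p$-harmonic. A point of $B_1$ that lies in $E_\theta(u_k)$ for infinitely many $k$ lies in $E_\theta(h)$. Hence, by Fatou's lemma and Lemma \ref{lem:size},
$$
\limsup_{k\to\infty}\int_{E_\theta(u_k)\cap B_1}|\nabla u_k|^q\,dy\le\int_{E_\theta(h)\cap B_1}|\nabla h|^q\,dy\le C_1\theta^{2+\alpha(q-1)},
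$$
which is a contradiction.
\end{proof}

We now put the two regimes together.

\begin{prop}\label{prop:sum}
Let $u$ solve \eqref{eq:main} in $B_{20}$, with $w\le1$ and $|f|\le1$. Then $u\in W^{2,q}(B_1)$ and $\|D^2u\|_{L^q(B_1)}\le C$.
\end{prop}

\begin{proof}
For $0<r\le8$ put
$$
S(r)=r^{-q}\int_{E_r\cap B_{1+r}}w^q\,dx.
$$

\medskip
\noindent{\bf Step 1: The degenerate scales are summable.}
Take $\theta=2^{-m}$ and $\Lambda$ from Lemma \ref{lem:decay} with $\e=\frac12\,9^{-3}8^{-q}$. Let $r\le1$, and let $\{x_j\}$ be a maximal $r$-separated subset of $B_{1+\theta r}$. The balls $B_r(x_j)$ cover $B_{1+\theta r}$, and no point lies in more than $9^3$ of the balls $B_{4r}(x_j)$. If $B_r(x_j)$ meets $E_{\theta r}$, then \eqref{eq:mono} shows that
$$
B_{4r}(x_j)\subset E_{8r}\cap B_{1+8r}.
$$
Applying Lemma \ref{lem:decay} to these balls and summing, we obtain
\begin{equation}\label{eq:iter}
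S(\theta r)\le\frac12S(8r)+Cr^{-q}\int_{B_3\cap\{w\le\Lambda r\}}w^q\,dx.
\end{equation}
The last term is summable over $r=2^{-k}$, $k\geq0$, since at every point
$$
\sum_{k\ge0}(2^kw)^q\,\chi_{\{2^kw\le\Lambda\}}\le2\Lambda^q.
$$
Summing \eqref{eq:iter} over $0\le k\le k_0$ therefore gives
$$
\sum_{k=m}^{k_0+m}S(2^{-k})\le\frac12\sum_{k=-3}^{k_0-3}S(2^{-k})+C.
$$
All these terms are finite, and those with $k<m$ are bounded by a constant because $w\le1$. We absorb the others and let $k_0\to\infty$, to get
\begin{equation}\label{eq:summable}
\sum_{k\ge-3}S(2^{-k})\le C.
\end{equation}

\medskip
\noindent{\bf Step 2: The scale at which the gradient becomes large.}
For $x\in B_1$ with $w(x)>0$, let $\rho(x)$ be the largest $r\in\{1,\frac12,\frac14,\dots\}$ such that
$$
x\notin E_r\qquad\text{and}\qquad w(x)\ge r.
$$
It exists since $w$ is continuous. By Vitali's lemma there are countably many such points $x_i$, with $\rho_i=\rho(x_i)$, for which the balls $B^i=B_{\rho_i/10}(x_i)$ are disjoint and the balls $B_{\rho_i/2}(x_i)$ cover $B_1\cap\{w>0\}$.

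Let $M_i=\sup_{B_{\rho_i}(x_i)}w$. Then $M_i\ge\rho_i$, and $w\ge M_i/2$ in $B_{\rho_i}(x_i)$. Thus Lemma \ref{lem:large} applies to $u(x_i+\rho_iy)/\rho_i$, and it gives
\begin{equation}\label{eq:local}
\int_{B_{\rho_i/2}(x_i)}|D^2u|^q\,dx\le C\rho_i^{3-q}M_i^q\le C\rho_i^{-q}\int_{B^i}w^q\,dx.
\end{equation}

If $w(x_i)<2\rho_i$, then $M_i\le4\rho_i$ and the right-hand side of \eqref{eq:local} is at most $C|B^i|$. These balls are disjoint and contained in $B_2$, so their total contribution is bounded.

If $w(x_i)\ge2\rho_i$, then $2\rho_i\le1$, and the maximality of $\rho_i$ forces $x_i\in E_{2\rho_i}$. By \eqref{eq:mono}, $B^i\subset E_{4\rho_i}\cap B_{1+4\rho_i}$. The balls of this kind with $\rho_i=2^{-k}$ therefore contribute at most $CS(2^{2-k})$.

\medskip
\noindent{\bf Conclusion:}
By \eqref{eq:summable} and Step 2, $u\in W^{2,q}_{\rm loc}(B_1\cap\{w>0\})$ and
$$
\int_{B_1\cap\{w>0\}}|D^2u|^q\,dx\le C.
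$$
It remains to apply Proposition \ref{prop:ext} to $F=\nabla u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After subtracting a constant and multiplying by a constant, we may assume that $\ell(x)=\xi\cdot x$ and
$$
\|u-\ell\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\le1.
$$
We must show that $\|D^2u\|_{L^q(B_{1/2})}\le C$. Let $L=L(p)\ge1$ be a constant, to be fixed in Case 2.

\medskip
\noindent{\bf Case 1: When $|\xi|\le L$.} Then $|u|\le L+1$, and Proposition \ref{prop:C1a} gives $w\le M$ in $B_{3/4}$ for some $M=M(p)\ge1$. For each $x\in B_{1/2}$, the function $80M^{-1}u(x+y/80)$ satisfies the assumptions of Proposition \ref{prop:sum}. The estimate follows by covering $B_{1/2}$ with finitely many balls of radius $1/80$.

\medskip
\noindent{\bf Case 2: When $|\xi|>L$.} Proposition \ref{prop:C1a}, applied to $u/|\xi|$, shows that $(u-\ell)/|\xi|$ is bounded in $C^{1,\beta}(B_{3/4})$ by a constant depending only on $p$. Its supremum norm is at most $1/L$. By interpolation we can fix $L(p)$ so large that
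$$
|\nabla u-\xi|\le\frac14|\xi|\quad\text{in }B_{3/4}.
$$
Lemma \ref{lem:large}, rescaled and with $M=\frac54|\xi|$, now applies in every ball $B_{1/4}(x)$ with $x\in B_{1/2}$. It bounds $D^2u$ in $L^q(B_{1/8}(x))$ in terms of $u-\ell$ and $f$ only. A finite covering completes the proof.
\end{proof}

\section{Application to the obstacle problem}
Let $\phi\in C^{1,1}(B_1)$. A solution of the $p$-obstacle problem is a minimizer of $\int_{B_1}|\nabla v|^p\,dx$ among the functions $v\ge\phi$ with prescribed boundary values. It is of class $C^1$ by \cite{Nor86} and \cite{Lin88}, and it is $p$-harmonic in $\Omega=\{u>\phi\}$. We write $\Gamma=\dd\Omega\cap B_1$.

By Theorem 1 in \cite{ALS15}, if $\|\phi\|_{C^{1,1}(B_1)}\le N$, then
\begin{equation}\label{eq:ALS}
\sup_{x\in B_r(y)}|u(x)-u(y)-\nabla u(y)\cdot(x-y)|\le C(p)Nr^2
\end{equation}
for all $y\in\Gamma\cap B_{1/2}$ and $r<1/2$. Theorem \ref{thm:main} turns this pointwise information into a Sobolev estimate.

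\begin{thm}\label{thm:obstacle}
Let $p\in(1,\infty)$ and let $u$ be a bounded solution of the $p$-obstacle problem in $B_1\subset\R^3$, with $\|\phi\|_{C^{1,1}(B_1)}\le N$. Let $q$ be as in \eqref{eq:q}. Then $u\in W^{2,q}(B_{1/8})$ and
$$
\|D^2u\|_{L^q(B_{1/8})}\le C\big(N+\|u\|_{L^\infty(B_1)}\big),
$$
where $C=C(p,\alpha,q)$. If $\Gamma$ meets $B_{1/4}$, the term $\|u\|_{L^\infty(B_1)}$ can be omitted.
\end{thm}

\begin{proof}
If $\Gamma\cap B_{1/4}=\emptyset$, then in $B_{1/4}$ either $u=\phi$ or $u$ is $p$-harmonic. The estimate is trivial in the first case and follows from Theorem \ref{thm:main} in the second.

Suppose that $\Gamma$ meets $B_{1/4}$, and let $x\in\Omega\cap B_{1/8}$. Then $d=\dist(x,\Gamma)<3/8$, and the distance is attained at some $y\in\Gamma\cap B_{1/2}$. The ball $B_{d/4}(x)$ is contained both in $\Omega$ and in $B_{5d/4}(y)$. By \eqref{eq:ALS}, $u$ differs there from an affine function by at most $CNd^2$. The rescaled form of \eqref{eq:W2q} gives
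$$
\int_{B_{d/8}(x)}|D^2u|^q\,dz\le CN^qd^3.
$$
By Vitali's lemma, $\Omega\cap B_{1/8}$ is covered by countably many of these balls for which the corresponding balls $B_{d/40}(x)$ are disjoint. Hence
$$
\int_{\Omega\cap B_{1/8}}|D^2u|^q\,dz\le CN^q.
$$
The field $F=\nabla u-\nabla\phi$ is continuous. It vanishes outside $\Omega$, since $u-\phi$ attains its minimum there. Proposition \ref{prop:ext} shows that $\|DF\|_{L^q(B_{1/8})}\le CN$, and the theorem follows.
\end{proof}

\begin{rem}
For $p>2$ some upper bound on $q$ is necessary. There is a non-trivial planar $p$-harmonic function, homogeneous of degree $1+\alpha_2$, where
$$
\alpha_2=\frac16\left(1+\frac1{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\right)<1,
$$
see \cite{IM89}. As a function on $\R^3$, it is not in $W^{2,q}_{\rm loc}$ for $q\ge2/(1-\alpha_2)$. This bound tends to $3$ as $p\to\infty$. We do not know the optimal exponent in $\R^3$.

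The dimension enters our argument in an essential way only through Theorem \ref{thm:hom}. In $\R^n$ the term $2K$ is replaced by the scalar curvature of the level sets, whose integral is not a topological quantity when $n\ge4$. The existence of second derivatives for large $p$ remains open in those dimensions.
\end{rem}

\section{Appendix}
We collect here the standard results used above. The first is the usual regularization, see \cite{DB83}, \cite{Lew83} and \cite{Tol84}.

\begin{prop}\label{prop:approx}
Let $u$ be $p$-harmonic in $B_1$. For $\e>0$, let $v_\e$ be the minimizer of $\int_{B_{7/8}}(\e^2+|\nabla v|^2)^{p/2}dx$ in $u+W^{1,p}_0(B_{7/8})$. Then $v_\e$ is smooth in $B_{7/8}$ and solves \eqref{eq:reg}, and $v_\e\to u$ in $C^1_{\rm loc}(B_{7/8})$ as $\e\to0$.
\end{prop}

The viscosity solutions of $\lap_p^Nu=0$ coincide with the $p$-harmonic functions by \cite{JLM01}; see also \cite{KMP12}. For the inhomogeneous equation we have the following.

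\begin{prop}\label{prop:C1a}
There is $\beta=\beta(p)\in(0,1)$ such that every bounded viscosity solution of \eqref{eq:main} in $B_1$, with $f\in C(B_1)\cap L^\infty(B_1)$, satisfies
$$
\|u\|_{C^{1,\beta}(B_r)}\le C(p,r)\big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\big),\qquad0<r<1,
$$
and
\begin{equation}\label{eq:C1aL1}
\|\nabla u\|_{C^{\beta}(B_{1/2})}\le C(p)\Big(\fint_{B_1}|\nabla u|\,dx+\|f\|_{L^\infty(B_1)}\Big).
\end{equation}
\end{prop}

The first estimate is Theorem 1.1 in \cite{APR17}. To deduce the second, note that $u$ satisfies the Pucci extremal inequalities with ellipticity constants $\min(1,p-1)$ and $\max(1,p-1)$. Let $\bar u$ be the mean of $u$ over $B_1$. The local maximum principle (Theorem 4.8 in \cite{CC95}) and Poincar\'e's inequality bound $\|u-\bar u\|_{L^\infty(B_{3/4})}$ by the right-hand side of \eqref{eq:C1aL1}. Now apply the first estimate to $u-\bar u$ in $B_{3/4}$.

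The next statement is a special case of Theorem 7.1 in \cite{CC95}, applied on small balls.

\begin{prop}\label{prop:linear}
Let $a^{ij}\in C^\beta(B_{3/4})$ be uniformly elliptic, let $f$ be bounded and continuous, and let $v$ be a bounded viscosity solution of $a^{ij}\dd_{ij}v=f$ in $B_{3/4}$. Then for every $1\le s<\infty$
$$
\|v\|_{W^{2,s}(B_{1/2})}\le C\big(\|v\|_{L^\infty(B_{3/4})}+\|f\|_{L^\infty(B_{3/4})}\big),
$$
where $C$ depends on $s$, $\beta$, the ellipticity constants and $\|a^{ij}\|_{C^\beta}$.
\end{prop}

Finally, derivatives extend across the zero set of a continuous function.

\begin{prop}\label{prop:ext}
Let $B$ be a ball and $1<s<\infty$. Let $F$ be a bounded continuous scalar or vector valued function on $B$. Suppose that $F\in W^{1,s}_{\rm loc}(\{F\ne0\})$ and $\int_{\{F\ne0\}}|DF|^s\,dx<\infty$. Then $F\in W^{1,s}(B)$, and $DF=0$ a.e.\ on $\{F=0\}$.
\end{prop}

\begin{proof}
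Define $F_\e$ componentwise by $F^i_\e=\operatorname{sign}(F^i)(|F^i|-\e)^+$. Then $F_\e$ vanishes near $\{F=0\}$, so $F_\e\in W^{1,s}(B)$ with $|DF_\e|\le|DF|\chi_{\{F\ne0\}}$. Since $F_\e\to F$ uniformly as $\e\to0$, the claim follows from weak compactness.
\end{proof}

\end{document}
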